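\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Ell}{\mathcal{E}ll}
\newcommand{\gko}{\mathbf{ko}}
\newcommand{\gku}{\mathbf{ku}}
\newcommand{\Glo}{\mathrm{Glo}}
\newcommand{\TMF}{\mathrm{TMF}}
\newcommand{\pic}{\mathrm{pic}}
\newcommand{\gl}{\mathrm{gl}_1}
\newcommand{\cross}{\mathrm{cr}}
\newcommand{\mmod}{/\!/}
\DeclareMathOperator{\Map}{Map}
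\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title[Integral equivariant sigma orientation]{The sigma orientation for integral equivariant elliptic cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every compact Lie group $G$, we construct Thom isomorphisms in genuine $G$-equivariant topological modular forms for virtual $G$-vector bundles whose Borel construction has a string structure. They form an $E_\infty$ orientation, natural in the group, and the space of such orientations is contractible. More generally, the equivariant $J$-homomorphism factors uniquely through the Borel theory of $\tau_{\le4}ko$, so that degree-four classes twist equivariant elliptic cohomology. This extends Ando's theorem from the circle and complex coefficients to all compact Lie groups and integral coefficients, and it supplies the equivariant sigma orientation conjectured by Lin and Yamashita.
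\end{abstract}
\keywords{Sigma orientation, equivariant elliptic cohomology, topological modular forms}
\subjclass[2020]{55N34, 55P91, 55P43}
\maketitle

\section{Introduction}

Let $R$ be an $E_\infty$-algebra over $\TMF$, for example $\TMF$ itself or the base ring of an oriented spectral elliptic curve. A string vector bundle has a Thom class in $R$-cohomology, given by the \emph{sigma orientation} of \cite{AHS,AHR}. Following Lurie's outline \cite{Lur}, Gepner and Meier \cite{GM} extend $R$ to a $G$-equivariant theory $R_G$ for every compact Lie group $G$. One would like the orientation to extend as well.

Ando \cite{And} posed this problem for the circle $\T$, and solved it for Grojnowski's complex-analytic theory \cite{Gro}. He constructed natural, stable and exponential Thom classes for virtual $\T$-oriented equivariant spin bundles whose Borel class $\lambda=p_1/2$ vanishes. In this paper we solve it for $R_G$.

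We write $X_G=EG\times_GX$ for the Borel construction of a $G$-space, and $V_G$ for that of a virtual $G$-vector bundle. A \emph{string structure} on $V_G$ is a null-homotopy of the composite $X_G\to BO\to\tau_{\le4}BO$.

\begin{Theorem}[\ref{t-thom}, \ref{t-ahs}]\label{t-intro}
Let $G$ be a compact Lie group, and let $V$ be a virtual real $G$-vector bundle of rank $d$ over a $G$-CW complex $X$. A string structure on $V_G$ determines a class $\gamma(V)\in R_G^d(X^V)$, multiplication by which is an equivalence
\[
F(X_+,R_G)\simeq F(X^V,\Sigma^dR_G)
\]
of $R_G$-modules in genuine $G$-spectra. These classes are stable, exponential, and natural in $X$, $G$ and $R$. Their images in Borel cohomology are the Thom classes of an $E_\infty$ map $M\mathrm{String}\to R$ which refines the sigma orientation of \cite{AHS}.
\end{Theorem}

This follows from a universal statement, which also says in what sense $\gamma$ is unique. For a compact abelian Lie group $A$, let $\gko(A)$ be the connective spectrum of virtual real representations, let $\pic_R(A)$ be the Picard spectrum of $R_A$-modules, and put
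\[
P(A)=\tau_{\ge0}\map(BA_+,\tau_{\le4}ko).
\]
These are presheaves on the global orbit category. Representation spheres give a map $J\colon\gko\to\pic_R$, and the Borel construction gives a map $b\colon\gko\to P$. The connective cover $M$ of the fiber of $b$ is the presheaf of rank-zero virtual representations with a string structure.

\begin{Theorem}[\ref{t-main}]\label{t-intro-main}
The space of null-homotopies of $J|_M$ is contractible. So is the space of pairs consisting of a map $\theta\colon P\to\pic_R$ and a homotopy $\theta b\simeq J$.
\end{Theorem}

In particular, maps $X_G\to K(\Z,4)$ twist $R_G^*(X)$, and the Thom spectrum of any equivariant spin bundle realizes the twist by $\lambda(V_G)$ (Corollary \ref{t-twist}). Lurie \cite[\S5]{Lur} sketched twists of this kind, under the name $2$-equivariance, together with their relation to the string orientation.

Ando's construction built on work of Rosu \cite{Ros} and Ando--Basterra \cite{AB}. It has since been extended in several directions. Ando and Greenlees \cite{AG} obtained a ring map to a rational $\T$-equivariant elliptic spectrum, for complex bundles with vanishing Borel classes $c_1$ and $c_2$. Berwick-Evans and Tripathy \cite{BT} constructed complex-analytic Thom classes for $U(n)$ and $Spin(2n)$ over the moduli stack of elliptic curves. The closest integral result is that of Lin and Yamashita \cite{LY}, who credit joint work with Meier. They orient string representations of a restricted class of groups in equivariant $\TMF$, and they conjecture that this can be done for all compact Lie groups; see also \cite[\S2.5]{LTY}. The case of Theorem \ref{t-intro} in which $X$ is a point provides these equivalences $S^V\otimes\TMF_G\simeq\Sigma^d\TMF_G$.

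\begin{Remark}
No nonequivariant orientation is used as input, so we obtain a construction of an $E_\infty$ map $M\mathrm{String}\to\TMF$ realizing the Witten genus. We do not compare it, as an $E_\infty$ map, with those of \cite{AHR}. We also do not consider multiplicative norms.
\end{Remark}

The outline of the obstruction theory is that of Ando, Hopkins and Rezk \cite{AHR}: one breaks the units into rational and telescopic localizations and a truncated remainder, the \emph{discrepancy}. The new point is that, when the group is allowed to vary, each piece of the obstruction vanishes separately. At height one this happens because translations act trivially on the coherent cohomology of an elliptic curve. Rationally it follows from the theorem of the cube. For the discrepancy, we build $M$ from cells $\Sigma^j\Sigma^\infty(\B\T)^{\wedge k}$, and we show that each factor of the elliptic curve lowers the range in which the discrepancy has homotopy.

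Section \ref{s-not} fixes notation. Section \ref{s-M} studies $M$, and Section \ref{s-units} studies units of order $p$ on powers of an elliptic curve. In Section \ref{s-obs} we show that the obstructions vanish, and in Section \ref{s-sigma} we deduce the theorems. Section \ref{s-comp} compares the result with \cite{AHS} and recovers Ando's theorem.

\section{Notation}\label{s-not}

\subsection{Presheaves}
Let $\Glo$ be the $\infty$-category of stacks $\B A$, for $A$ a compact abelian Lie group. Its mapping spaces are $\Map(\B A,\B A')\simeq\Hom(A,A')\times BA'$. Let $\Glo_2$ be the full subcategory on the groups for which $\pi_0A$ can be generated by two elements. The letter $T$ denotes a torus, and $\hat A=\Hom(A,\T)$.

We write $Y(A)$ for the value of a presheaf at $\B A$. Truncations and localizations of presheaves are formed objectwise. We write $\Map$ for mapping spaces and $\map$ for mapping spectra, and we regard abelian groups as discrete spectra. A spectrum is \emph{$n$-truncated} if $\pi_q=0$ for $q>n$.

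\subsection{Cross effects}
For a presheaf of spectra $Y$ on tori, put
\[
\cross_kY=\map(\Sigma^\infty(\B\T)^{\wedge k},Y).
\]
This is the summand of $Y(\T^k)$ which restricts trivially to the proper coordinate subtori.

Let $I(T)\subset\Z[\hat T]$ be the augmentation ideal, so that $\pi_0\Sigma^\infty(\B\T)^{\wedge k}=I^{\otimes k}$. For a presheaf $F$ of abelian groups on tori we have $\Hom(I^{\otimes k},F)=\cross_kF$, and the $I^{\otimes k}$ with $k\ge0$ are projective generators. We say that $F$ has \emph{degree $\le n$} if $\cross_kF=0$ for all $k>n$. We say that it has \emph{order $\ge n$} if it is a quotient of a sum of presheaves $I^{\otimes k}$ with $k\ge n$. The second property passes to quotients and extensions, and $F$ has order $\ge1$ if $F(1)=0$.

\subsection{Elliptic cohomology}
Let $\cE\to\mathcal M$ be the universal oriented spectral elliptic curve, and let $\cE_A=\Hom(\hat A,\cE)$. We use the following results of \cite{GM,GLP}; see also \cite[Theorem A]{LMN}.
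\begin{enumerate}
\item[(E1)] There are $E_\infty$-algebras $\TMF_A$ in genuine $A$-spectra, with coherent maps $\alpha^*\TMF_{A'}\to\TMF_A$ for $\alpha\colon\B A\to\B A'$, which are equivalences for injective $\alpha$. Their fixed points form the presheaf of $E_\infty$-rings $A\mapsto\Gamma(\cE_A,\cO)$.
\item[(E2)] There is an exact symmetric monoidal contravariant functor $\Ell_T$ from finite $T$-spectra to quasi-coherent sheaves on $\cE_T$, compatible with homomorphisms of tori. It sends $T/A_+$ to the structure sheaf of $\cE_A$, and $\Gamma\Ell_T(Z)\simeq\map_T(Z,\TMF_T)$, compatibly with products.
\end{enumerate}
For a $\TMF$-algebra $R$ put $R_A=R\otimes_{\TMF}\TMF_A$ and $\cO(A)=(R_A)^A$. Let $\pic_R(A)$ be the Picard spectrum of $R_A$-modules in genuine $A$-spectra. Then $\tau_{\ge1}\pic_R=\Sigma\,\gl\cO$.

A \emph{chart} is an $E_\infty$-ring $R$ with an \'etale map $\operatorname{Spec}R\to\mathcal M$ over which the Hodge bundle is trivial. Thus $\pi_*R=\pi_0R[v^{\pm1}]$, with $|v|=2$ and $\pi_0R$ smooth over $\Z$. If $R$ is an algebra over a chart, we write $E$ and $E_A$ for the base changes of $\cE$ and $\cE_A$ to $R$. Quasi-coherent sheaves on $\mathcal M$ are the same as $\TMF$-modules \cite{MM}. Hence $\cO(A)=\Gamma(E_A,\cO)$, statement (E2) holds over $R$, and tensor products of charts over $\TMF$ are charts.

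A map $B\to B'$ of commutative algebras is \emph{descendable} if $B$ lies in the thick tensor ideal of $B$-modules generated by $B'$. Such maps are stable under base change, and module categories, hence Picard spectra, satisfy descent along them \cite[\S3]{Mat}. There is a descendable map from $\TMF$ to a chart. Indeed $\TMF[1/n]\to\TMF(n)$ is a faithful finite Galois extension \cite{MM}, so one may take a finite Zariski cover of $\TMF(3)\times\TMF(4)$.

\begin{Lemma}\label{t-exterior}
If $R$ is an algebra over a chart, then there is a natural isomorphism of rings $\pi_*\cO(T)\cong\Lambda^*\hat T\otimes\pi_*R$, with $\hat T$ in degree $-1$. Consequently $\cO(T)\simeq\bigoplus_j\Lambda^j\hat T\otimes\Sigma^{-j}R$, naturally in the homotopy category.
\end{Lemma}

\begin{proof}
By base change we may suppose that $R$ is a chart. The descent spectral sequence shows that $\cO(\T)$ is free on $1$ and a class $x$ of degree $-1$ coming from $H^1$. Since $R$ is even, $x$ restricts to zero at the origin, is primitive, and has square zero. Now use $\cO(\T^n)=\cO(\T)^{\otimes_Rn}$ and send $\chi\in\hat T$ to $\chi^*x$.
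\end{proof}

\subsection{Representations}
Let $\gko(A)$ and $\gku(A)$ be the group completions of the topological groupoids of orthogonal and unitary representations of $A$. One-point compactification is natural and symmetric monoidal, so $V\mapsto S^V\otimes R_A$ defines $J\colon\gko\to\pic_R$ (compare \cite{BL}). The presheaves $P$ and $M$ are those of the introduction.

Isotypical decomposition gives $\gku(A)=\bigoplus_{\hat A}ku$. Likewise $\gko(A)$ has a summand $ko$ for each real character and a summand $ku$ for each conjugate pair of non-real characters. Since $(\B\T)(A)=\hat A\times B\T$, the inclusion of one-dimensional representations induces an equivalence of presheaves
\begin{equation}\label{e-ku}
ku\otimes_{\Sigma^\infty_+B\T}\Sigma^\infty_+\B\T\simeq\gku,
\end{equation}
where $ku$ and $B\T$ are constant. Finally put $N(A)=\tau_{\ge0}\map(BA_+,\Sigma^2\Z)$, so that $\Omega^\infty N=\B\T$.

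\section{Representations with a string structure}\label{s-M}

In this section all presheaves are restricted to $\Glo_2$.

\subsection{Reduction to tori}
Let $i$ be the inclusion of the tori in $\Glo_2$, let $i_!$ be left Kan extension, and let $\delta Y$ be the cofiber of $i_!i^*Y\to Y$. The functor $\delta$ preserves colimits and connectivity. It kills the presheaves $\Sigma^\infty_+\B T$, and so it kills constant presheaves and, by \eqref{e-ku}, $\gku$. If $Y$ vanishes on tori then $\delta Y=Y$.

Embed $A=\T^a\times\Z/n_1\times\Z/n_2$ in $T=\T^{a+2}$. Let $T^\bullet=T\times(T/A)^\bullet$ be the cobar construction of $T\to T/A\leftarrow1$, which is a cosimplicial torus under $A$. Then
\begin{equation}\label{e-delta}
(i_!i^*Y)(A)\simeq|Y(T^\bullet)|.
\end{equation}
Indeed, both sides preserve colimits in $i^*Y$, so it suffices to treat $Y=\Sigma^\infty_+\B S$ with $S$ a torus. That case holds because $\Hom(T/A,S)$ acts freely on $\Hom(T,S)$ with quotient $\Hom(A,S)$. Formula \eqref{e-delta} shows also that $\delta N=0$.

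For $n=0,1,2,4$ put $P_n(A)=\tau_{\ge0}\map(BA_+,\Sigma^n\pi_nko)$.

\begin{Lemma}\label{t-P4}
We have $\delta P_4=0$, and $H^4(BA;\Z)$ is spanned by products of classes of degree two.
\end{Lemma}

\begin{proof}
By the Eilenberg--Moore theorem, $|C^*(BT^\bullet)|\simeq C^*(BA)$. The associated spectral sequence has
\[
E^2_{s,t}=\operatorname{Tor}_s^{H^*B(T/A)}(H^*BT,\Z)^t\Longrightarrow H^{t-s}(BA).
\]
This is the Koszul homology of two nonzero elements $n_1x_1,n_2x_2$ in a polynomial ring over $\Z$. It therefore vanishes unless $s\le1$ and $t$ is even. The even cohomology comes from $s=0$, which gives the second claim. Moreover, on nonzero terms the conditions $t-s\le4$ and $t\le4$ are equivalent. So truncation to cohomological degrees $\le4$ commutes with this realization, and \eqref{e-delta} gives the first claim.
\end{proof}

\begin{Lemma}\label{t-onto}
The map $b$ is onto on $\pi_0$, so $M\to\gko\to P$ is a cofiber sequence. The Postnikov tower of $ko$ induces a filtration of $P$ with layers $P_0,P_1,P_2,P_4$.
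\end{Lemma}

\begin{proof}
We claim that for $n=0,1,2,4$, each element of $H^n(BA;\pi_nko)$ is the characteristic class of a virtual representation whose classifying map lifts to $\tau_{\ge n}ko$. Let $\epsilon,\epsilon'$ range over real characters and $L,L'$ over complex ones. For $n=0$ use trivial representations, and for $n=1$ use $\epsilon-1$. For $n=2$ use $(\epsilon-1)(\epsilon'-1)$ and the realification of $L-1$; their classes $w_2$ span by the K\"unneth theorem. For $n=4$ use the realification of $(L-1)(L'-1)$ and Lemma \ref{t-P4}.

By induction, $\pi_0\gko(A)\to\pi_0\map(BA_+,\tau_{\le n}ko)$ is onto for each $n\le4$. So the maps in this tower are onto on $\pi_0$, and its fiber sequences survive passage to connective covers.
\end{proof}

\begin{Lemma}\label{t-Phi}
Let $\Phi$ be the cofiber of realification $\gku_{hC_2}\to\gko$. Then $\Phi$ is rationally trivial and $T(1)$-acyclic at every prime. Moreover $\pi_0\Phi(A)=\F_2[\Hom(A,\pm1)]$, and $\pi_q\Phi=0$ for $q=1,2,3$.
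\end{Lemma}

\begin{proof}
Conjugate pairs of non-real characters contribute nothing. So $\Phi(A)$ is a sum of copies of the cofiber of $ku_{hC_2}\to ko$, indexed by the real characters. This map is a rational equivalence by inspection. It is a $T(1)$-equivalence because $KU_{hC_2}\simeq KO$ (see \cite{Rog}) and bounded-above spectra are $T(1)$-acyclic.

The homotopy orbit spectral sequence for $ku_{hC_2}$ has $\Z,\Z/2,\Z/2$ in total degrees $0,1,2$. On $\pi_0$ the map to $ko$ is multiplication by $2$. It is onto on $\pi_1$ because conjugation of $\C$ has determinant $-1$, and onto on $\pi_2$ because the Bott class realifies to $\eta^2$. So it is bijective in these two degrees. Finally $\pi_3ko=0$.
\end{proof}

\begin{Proposition}\label{t-deltaM}
The presheaf $\delta M$ is $4$-connective and rationally trivial.
\end{Proposition}

\begin{proof}
Let $r\le2$ be the dimension of $\Hom(A,\pm1)$ over $\F_2$. We have $\delta\gko=\delta\Phi$, and $\pi_0\Phi$ is constant on tori. By Lemma \ref{t-Phi}, $\delta\gko(A)$ is rationally trivial, its $\pi_0$ has order $2^{2^r-1}$, and its next three homotopy groups vanish.

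On the other side, $\delta P_0=\delta P_4=0$. The cofibers of $\Sigma\F_2\to P_1$ and $N/2\to P_2$ are the discrete presheaves $H^1(BA;\F_2)$ and $H^3(BA;\Z)[2]$. These vanish on tori, so they are $\delta P_1$ and $\delta P_2$. Since $H^3(BA;\Z)\cong\Z/\gcd(n_1,n_2)$, the spectrum $\delta P(A)$ is discrete of order $2^{r+\binom r2}$.

The two orders agree for $r\le2$. By Lemma \ref{t-onto}, $\pi_0\delta\gko\to\pi_0\delta P$ is onto, hence bijective. The result follows from the long exact sequence.
\end{proof}

\subsection{Cells}

\begin{Lemma}\label{t-pi0}
On tori, $\pi_1M=0$, and there is a surjection $I^{\otimes3}\to\pi_0M$ whose kernel has order $\ge2$.
\end{Lemma}

\begin{proof}
The groups $\pi_1\gko(T)$ and $\pi_1P(T)$ are both $\pi_1ko$. The map to $\pi_2P(T)=\pi_2ko\oplus H^2(BT;\Z)$ is onto, because the realification of the Bott class times $L-1$ maps to $\pm c_1L$. So $\pi_1M=0$, and $\pi_0M(T)$ is the group of virtual representations whose rank, $w_2$ and $\lambda$ vanish.

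Let $\rho$ denote realification. Every real virtual representation of rank zero is $\rho(x)$ for some $x\in I$, and the kernel of $\rho$ on $I$ is $\{y-\bar y\mid y\in I\}$. The Chern classes give isomorphisms $c_1\colon I/I^2\cong\hat T$ and $c_2\colon I^2/I^3\cong H^4(BT;\Z)$. If $w_2\rho(x)=0$, then $c_1x=2c_1L$ for some $L$, and after subtracting $L-\bar L$ we may suppose that $x\in I^2$. Then $\lambda\rho(x)=\pm c_2x$. It follows that $\pi_0M=\rho(I^3)$.

An element $y-\bar y$ lies in $I^3$ exactly when $y\in I^2$. So the kernel of $I^3\to\pi_0M$ is a quotient of $I^2$, and has order $\ge2$.

Since $I$ is generated by a regular sequence, $I^3$ is the third symmetric power of $I$ over $\Z[\hat T]$; this presentation is the one behind \cite{AHS}. Thus the kernel of $I^{\otimes3}\to I^3$ is spanned by symmetry relations and by relations which move a factor $u\in I$ from one slot to another. These are images of natural maps from $I^{\otimes3}$ and $I^{\otimes4}$. The kernel in the statement is therefore an extension of presheaves of order $\ge2$.
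\end{proof}

\begin{Proposition}\label{t-cells}
Let $D$ be a $3$-truncated presheaf of spectra on $\Glo_2$. Suppose that $\pi_q\cross_kD=0$ in each of the ranges
\begin{equation}\label{e-ranges}
q\ge2,\ k\ge1;\qquad q\ge1,\ k\ge2;\qquad q\ge0,\ k=3.
\end{equation}
Then $\Map(M,D)$ is contractible.
\end{Proposition}

\begin{proof}
By Proposition \ref{t-deltaM}, $\Map(\delta M,D)$ is contractible, so it suffices to work on tori. Put $X_{j,k}=\Sigma^j\Sigma^\infty(\B\T)^{\wedge k}$. Every homomorphism $I^{\otimes k}\to\pi_jY$ is induced by a map $X_{j,k}\to Y$.

Starting from $M^0=M$, we construct $j$-connective presheaves $M^j$ for $j\le4$. The presheaf $M^{j+1}$ is the cofiber of a map to $M^j$, onto on $\pi_j$, from a sum of cells $X_{j,k}$ with $(j,k)$ in the ranges \eqref{e-ranges}. For $j=0$ use the surjection of Lemma \ref{t-pi0}. By that lemma $\pi_1M^1$ is its kernel, so for $j=1$ we can use cells with $k\ge2$.

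The spectrum $M(1)=\tau_{\ge8}ko$ is $4$-connective. So is $X_{j,k}(1)$ for all $(j,k)$ in \eqref{e-ranges}, since it is $(j+2k)$-connective. Hence each $M^j(1)$ is $4$-connective. For $j=2,3$ it follows that $\pi_jM^j$ has order $\ge1$, and the construction continues.

The spaces $\Map(X_{j,k},D)=\Omega^{\infty+j}\cross_kD$ and $\Map(M^4,D)$ are contractible. By descending induction, so is each $\Map(M^j,D)$.
\end{proof}

\section{Units of order $p$ on an elliptic curve}\label{s-units}

In this section $R$ is a chart, $p$ is a prime, $\Gamma=\cO(\T)$, and tensor products are over $R$. A \emph{sheaf} will mean a functor from $E_\infty$ $R$-algebras to connective spectra which satisfies descent along descendable maps. If $U$ is a sheaf, then so is
\[
(\partial U)(B)=\operatorname{fib}\bigl(U(\Gamma\otimes B)\to U(B)\bigr),
\]
where the map is restriction to the origin of $E$.

\begin{Lemma}\label{t-drop}
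If a sheaf $U$ is $n$-truncated, with $n\ge0$, then $\partial U$ is $(n-1)$-truncated.
\end{Lemma}

\begin{proof}
We first show that $\Gamma\to R$ is descendable. Let $K$ be its fiber. By Lemma \ref{t-exterior}, $\pi_*\Sigma K$ is free over $\pi_*R$ on a class of degree zero. The periodic resolution of $\pi_*R$ over $\pi_*\Gamma=\pi_*R[x]/x^2$ builds the $\Gamma$-module $R$ from $\Gamma$ by attaching cells of dimension zero. Since $\pi_{-1}\Sigma K=0$, the generator $\Gamma\to\Sigma K$ extends to a $\Gamma$-linear map $R\to\Sigma K$, which is an equivalence. So $\Gamma$ is an extension of two shifts of $R$.

It follows that $U(\Gamma\otimes B)$ is the totalization of a cosimplicial $n$-truncated spectrum whose zeroth term is $U(B)$. Therefore $\pi_nU(\Gamma\otimes B)\to\pi_nU(B)$ is injective.
\end{proof}

We apply this to the sheaves $U_j(B)=\tau_{\ge0}\map(\Sigma^j\F_p,\pic(B))$. Their homotopy groups are killed by $p$. For $j\ge1$ the functor $\Omega^\infty U_j$ is corepresented by $R\otimes K(\Z/p,j-1)_+$, and so it preserves all limits.

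\begin{Lemma}\label{t-U3}
We have $U_4=0$, so $U_3$ is discrete. The maps from $U_3(B)$ to $U_3(\Gamma\otimes B)$ and to $U_3(\cO(\Z/p)\otimes B)$ are isomorphisms.
\end{Lemma}

\begin{proof}
The $p$-localization of $B$ is $E(2)$-local. By the fracture squares, $B$ is an iterated pullback of $L_{K(2)}B$, of $K(1)$-local algebras, and of algebras in which $p$ is invertible. The space $K(\Z/p,m)$ is $K(n)$-acyclic for $m>n$ \cite{RW}. So $U_4$ vanishes on all three kinds of algebra, and $U_3$ vanishes on the last two. Hence $U_4=0$ and $U_3(B)=U_3(L_{K(2)}B)$.

The claim about $\Gamma$ follows from Lemma \ref{t-drop}. For the other claim we may suppose that $B$ is $K(2)$-local. Over $L_{K(2)}R$ the subgroup $E[p]$ lies in the formal group of $E$, which the orientation identifies with the Quillen formal group. Thus $\cO(\Z/p)\otimes B\simeq B^{B\Z/p}$. Finally
\[
U_3(B^{B\Z/p})=\Map(B\Z/p,U_3(B))=U_3(B),
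\]
because $U_3(B)$ is discrete.
\end{proof}

Lemma \ref{t-drop} now shows that $\partial U_0$ is $2$-truncated. We need to gain one more degree.

\begin{Proposition}\label{t-units}
The sheaf $U_0$ is $3$-truncated, $\partial U_0$ is $1$-truncated, $\partial^2U_0$ is discrete, and $\partial^3U_0=0$.
\end{Proposition}

\begin{proof}
By the two lemmas, it suffices to show that $\partial U_2=0$. They show that $U_2$ is $1$-truncated, that $\partial U_2$ is discrete, and that $\partial^2U_2=0$.

Let $\xi\in\pi_0\partial U_2(B)\subset\pi_0U_2(\Gamma\otimes B)$, and let $m$ be the addition of $E$. The class $m^*\xi-\mathrm{pr}_1^*\xi-\mathrm{pr}_2^*\xi$ vanishes on both axes of $E\times E$, so it lies in $\pi_0\partial^2U_2(B)=0$. It follows that $[p]^*\xi=p\xi=0$.

The map $[p]\colon E\to E$ is faithfully flat, with \v Cech nerve $E\times E[p]^\bullet$. Let $C^\bullet=\Gamma\otimes\cO(\Z/p)^{\otimes\bullet}\otimes B$ be the resulting cosimplicial ring. Then $\Gamma\otimes B=\Tot C^\bullet$, and so $U_2(\Gamma\otimes B)=\Tot U_2(C^\bullet)$. The kernel of $[p]^*$ on $\pi_0$ is therefore $H^1$ of the cosimplicial group $\pi_1U_2(C^\bullet)=U_3(C^\bullet)$. By Lemma \ref{t-U3} this group is constant with value $U_3(B)$. So the kernel is zero, and $\xi=0$.
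\end{proof}

\section{Vanishing of the obstructions}\label{s-obs}

In this section presheaves are again restricted to $\Glo_2$. Let $\cP\subset\pic_R$ be the subpresheaf consisting of the components in the image of $J$. Throughout, $Y$ denotes one of the following:
\begin{enumerate}
\item[(a)] $Y=\cP$, where $R$ is a chart;
\item[(b)] $Y=\gl\cO$, where $R$ is any algebra over a chart.
\end{enumerate}
We shall prove that $\Map(M,Y)$ is contractible.

\subsection{Line bundles}
Call a presheaf of $\Q$-vector spaces on tori \emph{tame} if it has a decreasing filtration, finite on each torus, each of whose quotients either has degree $\le2$ or has the form $\Lambda^j\hat T\otimes W$ for a $\Q$-vector space $W$. The functor $\Lambda^j\hat T\otimes\Q$ is simple, so subquotients of tame presheaves are tame.

\begin{Lemma}\label{t-pic}
Each $\pi_nY\otimes\Q$ is tame. In case (a), the group $\pi_0\cross_3Y$ is torsion-free.
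\end{Lemma}

\begin{proof}
By Lemma \ref{t-exterior}, each $\pi_n\cO\otimes\Q$ is tame. The group $(\pi_0\cO(T))^\times$ is filtered with quotients $(\pi_0R)^\times$ and $\Lambda^j\hat T\otimes\pi_jR$ for $j\ge1$. So only $\pi_0\cP$ remains.

This is the sum of a constant presheaf and the image of the virtual representations $V$ of rank zero. By (E2), such a $V$ gives a locally free sheaf $\Ell_T(S^{-V})$ of rank one on $E_T$, whose sections are the module maps $R_T\to S^V\otimes R_T$. The sheaf is trivial exactly when there are sections for $V$ and $-V$ with product $1$, and the same holds for the module. So it suffices to prove both claims for the group of locally free sheaves of rank one on $E_T$.

That group is $\pi_0\Gamma(E_T,BGL_1\cO)$, and we use the Zariski descent spectral sequence, as in \cite{MS}. It converges to $\pi_{t-s}$, and its terms are
\[
E_2^{s,1}=H^s(E_T,(\pi_0\cO)^\times),\qquad E_2^{s,t}=\Lambda^s\hat T\otimes\pi_{t-1}R\quad(t\ge2).
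\]
The term $E_2^{0,1}$ is constant, and $E_2^{1,1}$ has degree $\le2$ by the theorem of the cube. This proves tameness. After applying $\cross_3$, all terms of total degree one vanish, and the only term of total degree zero is $\cross_3E_2^{3,3}=\pi_2R$. So the third cross effect is a subgroup of $\pi_2R$, which is torsion-free.
\end{proof}

\subsection{The discrepancy}
Let $L$ be the finite localization of spectra which kills the finite $p$-torsion spectra of type $\ge3$, for all primes $p$. Let $DZ$ be the fiber of $Z\to LZ$. Then
\begin{equation}\label{e-D}
DZ\simeq\bigoplus_p\colim_a\map(F_{p,a},Z),
\end{equation}
where $\{F_{p,a}\}_a$ is a tower of generalized Moore spectra of type $3$ with bottom cell in dimension zero \cite[\S\S4, 7]{HS}. The next lemma is a variant of the truncation theorem for the discrepancy spectrum in \cite{AHR}.

\begin{Lemma}\label{t-trunc}
Suppose that each $\map(F_{p,a},Z)$ is bounded above, and that $\Map(\Sigma^m\F_p,Z)$ is contractible for every $p$. Then $\pi_qDZ=0$ for $q\ge m$.
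\end{Lemma}

\begin{proof}
Suppose that $Z'=\map(F_{p,a},Z)$ is nonzero, and let $\pi_tZ'$ be its top homotopy group. This group is killed by a power of $p$, so $\pi_t\map(\F_p,Z')=\Hom(\F_p,\pi_tZ')\ne0$. But $\map(\F_p,Z')=\map(\F_p\otimes F_{p,a},Z)$ is a finite sum of spectra $\Sigma^{-c}\map(\F_p,Z)$ with $c\ge0$. Hence $t<m$. Now use \eqref{e-D}.
\end{proof}

\begin{Proposition}\label{t-disc}
The space $\Map(M,DY)$ is contractible.
\end{Proposition}

\begin{proof}
We check the hypotheses of Proposition \ref{t-cells}, by applying Lemma \ref{t-trunc} to $Y(A)$ and to the summands $\cross_kY$.

A high suspension of $F_{p,a}$ is a suspension spectrum, and an iterated loop space of $\Omega^\infty Y(A)$ is an iterated loop space of $\Omega^\infty\cO(A)$. Since $\cO(A)$ is a $\TMF$-module, $\map(F_{p,a},\cO(A))=0$. So $\map(F_{p,a},Y(A))$ is bounded above. Since $U_4=0$, the presheaf $DY$ is $3$-truncated.

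It remains to show that $\Map(\Sigma^q\F_p,\cross_kY)$ is contractible in the ranges \eqref{e-ranges}. In case (b) this space is $\Omega^{\infty+q+1}\partial^kU_0(R)$. In case (a) with $q\ge1$ it is $\Omega^{\infty+q}\partial^kU_0(R)$. These are contractible by Proposition \ref{t-units}.

Finally consider case (a) with $(q,k)=(0,3)$. By Lemma \ref{t-pic}, $\pi_0\cross_3\cP$ is torsion-free, so the space is $\Map(\F_p,\tau_{\ge1}\cross_3\cP)$. Since $\tau_{\ge1}\cP(T)=\tau_{\ge1}\pic(\cO(T))$, this is a union of components of $\Omega^\infty\partial^3U_0(R)\simeq*$.
\end{proof}

\subsection{Heights one and two}

\begin{Lemma}\label{t-tel}
Let $\Psi$ be an exact functor from spectra to $T(n)$-local spectra, where $n=1$ or $2$. Then $\map(M,\Psi\cO)=0$.
\end{Lemma}

\begin{proof}
The values of $P$ are bounded, and so they are acyclic for $T(1)$ and $T(2)$. The values of $\gko$ are $T(2)$-acyclic. This settles the case $n=2$. For $n=1$, Lemma \ref{t-Phi} gives $\map(M,\Psi\cO)=\map(\gku,\Psi\cO)^{hC_2}$.

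Let $\beta\in\pi_2\Sigma^\infty_+B\T$ be the Bott class. Snaith's theorem \cite{Sna} says that $\Sigma^\infty_+B\T[\beta^{-1}]\simeq KU$. So $\gku$ is $T(1)$-equivalent to $\Sigma^\infty_+\B\T[\beta^{-1}]$, where $B\T$ acts on $\B\T$ by multiplication. Therefore
\[
\map(\gku,\Psi\cO)=\lim\bigl(\Psi\cO(\T)\xleftarrow{\ \beta\ }\Sigma^2\Psi\cO(\T)\xleftarrow{\ \beta\ }\cdots\bigr).
\]
It suffices to show that the $R$-linear map $\beta\colon\Sigma^2\cO(\T)\to\cO(\T)$ is null, and for this we may suppose that $R$ is a chart. The action of $B\T$ is given by
\[
\cO(\T)\xrightarrow{m^*}\cO(\T)\otimes_R\cO(\T)\longrightarrow\cO(\T)^{B\T},
\]
where the second map comes from $\cO(\T)\to R^{B\T}$ on the first factor. The class $x$ is primitive, and it maps to zero in the even ring $R^{B\T}$. So the composite sends the basis $1,x$ to constant classes, and $\beta$ kills this basis.
\end{proof}

\subsection{The rational part}

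\begin{Lemma}\label{t-rat}
Let $Z$ be a presheaf of rational spectra whose homotopy groups are tame on tori. Then $\map(M,Z)=0$.
\end{Lemma}

\begin{proof}
By Proposition \ref{t-deltaM} we may work on tori. Since $M$ is connective, the Postnikov tower of $Z$ and the filtrations of its homotopy groups reduce us to showing that $\map(M,F)=0$ when $F$ has degree $\le2$ or $F=\Lambda^j\hat T\otimes W$. A rational polynomial functor on lattices is a finite sum of retracts of functors $\hat T^{\otimes j}\otimes W$.

We claim that $\map(\gko,F)$ and $\map(P,F)$ are discrete. The map $\Sigma^\infty_+B\T\to ku$ is a rational equivalence. So by \eqref{e-ku} and Lemma \ref{t-Phi}, $\gko$ is rationally a retract of $\Sigma^\infty_+\B\T$, and $\map(\gko,F)$ is a retract of the discrete spectrum $F(\T)$.

Rationally $P$ is an extension of the constant presheaf $\Q$ by $P_4$, and the cup product identifies $P_4$ with the symmetric summand of $N\otimes N$. So it is enough to show that $\map(N\otimes N,F)$ is discrete for $F=\hat T^{\otimes j}\otimes W$. As $W$ is a retract of a product of copies of $\Q$, we may take $W=\Q$.

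Let $K_n=\Omega^\infty\Sigma^nN$, so that $N\otimes N=\colim_n\Sigma^{-2n}\Sigma^\infty K_n\wedge K_n$. We have $K_n=|\B T_\bullet|$ for the simplicial torus $T_\bullet=\T\otimes\tilde\Z[S^n_\bullet]$. The cosimplicial lattice $\hat T_\bullet$ has cohomology $\Z$, in degree $n$. By the Eilenberg--Zilber theorem, the homotopy of
\[
\map(\Sigma^\infty_+(K_n\times K_n),F)=\Tot(\hat T_\bullet\oplus\hat T_\bullet)^{\otimes j}\otimes\Q
\]
is finite-dimensional and concentrated in degree $-nj$. The summand belonging to $K_n\wedge K_n$ is zero if $j\le1$. For $j\ge2$ it lies in degree $(2-j)n$ after the shift by $2n$. The limit over $n$ is thus zero if $j\ne2$, and discrete if $j=2$. This proves the claim.

By Lemma \ref{t-onto}, $\map(P,F)\to\map(\gko,F)$ is injective on $\pi_0$. So $\map(M,F)$ is discrete. It equals $\Hom(\pi_0M,F)$, and it is a subquotient of $F(\T)$. If $F$ has degree $\le2$, it vanishes because $\pi_0M$ is a quotient of $I^{\otimes3}$. If $F=\Lambda^j\hat T\otimes W$ with $j\ge3$, it vanishes because $F(\T)=0$.
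\end{proof}

\begin{Theorem}\label{t-vanish}
In cases (a) and (b), the space $\Map(M,Y)$ is contractible.
\end{Theorem}

\begin{proof}
By Proposition \ref{t-disc}, it suffices to show that $\map(M,LY)=0$. Let $\Psi_p$ be one of the functors $L_{T(1)}$, $L_{T(2)}$, $L_{T(1)}L_{T(2)}$ at the prime $p$. The arithmetic and chromatic fracture squares express $LY$ as a finite limit of $Y_\Q$, the three presheaves $\prod_p\Psi_pY$, and their rationalizations.

Lemmas \ref{t-pic} and \ref{t-rat} give $\map(M,Y_\Q)=0$. By the theorem of Bousfield and Kuhn \cite{Kuh}, $L_{T(n)}Z$ depends functorially only on a connected cover of the pointed space $\Omega^\infty Z$. So $\Psi_pY$ is $\Sigma\Psi_p\cO$ in case (a) and $\Psi_p\cO$ in case (b). Lemma \ref{t-tel} therefore disposes of the products.

For their rationalizations, consider the exact functor $\Psi=(\prod_p\Psi_p)_\Q$. Lemma \ref{t-exterior} gives $\pi_n\Psi\cO(T)=\bigoplus_j\Lambda^j\hat T\otimes\pi_{n+j}\Psi R$. This is tame, so Lemma \ref{t-rat} applies again.
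\end{proof}

\section{The sigma orientation}\label{s-sigma}

Now let $R$ be any $E_\infty$-algebra over $\TMF$.

\subsection{Reduction to two generators}
The following nilpotence argument is modeled on \cite{MNN}.

\begin{Lemma}\label{t-kan}
The presheaf of connective spectra $\pic_R$ on $\Glo$ is right Kan extended from $\Glo_2$.
\end{Lemma}

\begin{proof}
Let $Q=(\Z/p)^3\subset T=\T^3$. Extend each nontrivial character of $Q$ to $T$, and let $W$ be the sum of these extensions. Let $\Delta\subset\cE^3$ be the sum of the divisors given by their kernels. The $p$-torsion of an elliptic curve over an algebraically closed field has rank at most two, so $\cE[p]^3$ lies set-theoretically in $\Delta$. By (E2),
\[
(S^{\infty W}\otimes\TMF_Q)^Q=\colim_n\Gamma(\cE[p]^3,\cO(n\Delta))=0.
\]
So some power of the Euler class of $W$ vanishes, and $\TMF_Q$ is a retract of $F(S(nW)_+,\TMF_Q)$ for some $n$. The sphere $S(nW)$ is a finite $Q$-complex without fixed points. Hence, if $Z$ is the disjoint union of the orbits $Q/H$ with $H\ne Q$, the map $\TMF_Q\to F(Z_+,\TMF_Q)$ is descendable.

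We show that $\pic_R$ agrees with the Kan extension at $A$, by induction on the dimension of $A$ and then on its number of components. Extend both to limit-preserving functors on presheaves of spaces. If $A$ is not in $\Glo_2$, choose a surjection $A\to Q$ for some $p$. Then $R_A\to F(Z_+,R_A)$ is descendable.

For $A'\subset A$ of finite index, modules over $F(A/A'_+,R_A)$ in $A$-spectra are $R_{A'}$-modules in $A'$-spectra \cite{BDS}. So descent says that $\pic_R$ inverts the map
\[
|Z^{\bullet+1}\mmod A|\longrightarrow\B A.
\]
No group in $\Glo_2$ surjects onto $Q$, so this map is an equivalence on $\Glo_2$, and the Kan extension inverts it too. Each $Z^{n+1}\mmod A$ is a disjoint union of objects $\B A'$ with $A'$ a proper subgroup of $A$, where the inductive hypothesis applies.
\end{proof}

\subsection{The universal orientation}

\begin{Theorem}\label{t-main}
The space $\mathcal S(R)$ of null-homotopies of $J|_M\colon M\to\pic_R$ on $\Glo$ is contractible. So is the space of factorizations of $J$ through $b\colon\gko\to P$.
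\end{Theorem}

\begin{proof}
By Lemma \ref{t-kan}, both spaces may be computed on $\Glo_2$. There $P$ is the cofiber of $M\to\gko$ by Lemma \ref{t-onto}, so the two spaces agree.

If $R$ is a chart, then $\mathcal S(R)$ is a path space of $\Map(M,\cP)$, so it is contractible by case (a) of Theorem \ref{t-vanish}. If $R$ is an algebra over a chart, then $\mathcal S(R)$ is nonempty by base change. It is therefore equivalent to $\Omega\Map(M,\pic_R)=\Map(M,\gl\cO)$, which is contractible by case (b).

In general, choose a descendable map $\TMF\to R'$ with $R'$ a chart. Each map $R_A\to R_A\otimes_{\TMF}R'$ is descendable, and so
\[
\mathcal S(R)\simeq\Tot\mathcal S(R\otimes_{\TMF}R'^{\,\otimes\bullet+1}).
\]
This is a limit of contractible spaces.
\end{proof}

We write $\theta\colon P\to\pic_R$ for the resulting map. By uniqueness it is compatible with base change in $R$.

\subsection{Thom classes}
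Let $G$ be a compact Lie group. As in \cite{GM}, the theory for $G$ is obtained by Kan extension from abelian groups. That is, $R_G$ is the $E_\infty$-algebra in genuine $G$-spectra representing
\[
Z\longmapsto\lim_{\alpha\colon\B A\to\B G}\map_A(\alpha^*Z,R_A).
\]
A $G$-space $X$ gives a presheaf $X\mmod G$ on $\Glo$. A point $x\colon\B A\to X\mmod G$ is a homomorphism $A\to G$ together with a point of $X$ fixed by it. A virtual $G$-vector bundle $V$ gives a map $X\mmod G\to\Omega^\infty\gko$, sending $x$ to the fiber $V_x$.

Restriction to fibers is an equivalence
\begin{equation}\label{e-fibers}
\map_G(X^V,R_G)\simeq\lim_{x\colon\B A\to X\mmod G}\map_{R_A}(J(V_x),R_A).
\end{equation}
To see this, note that $X\mmod G=\colim_\alpha\alpha^*X\mmod A$, which reduces us to abelian $G$. Both sides turn colimits in $X$ into limits, so we may take $X=G/A$. Then \eqref{e-fibers} is the induction adjunction.

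Also,
\begin{equation}\label{e-borel}
\Map(X\mmod G,\Omega^\infty P)\simeq\Map(X_G,\Omega^\infty\tau_{\le4}ko).
\end{equation}
Indeed $X_G=(X\mmod G)(1)$, and the corresponding formula holds for representable presheaves by definition and is preserved by colimits.

\begin{Theorem}\label{t-thom}
Let $V$ have rank $d$. A string structure on $V_G$ determines a class $\gamma(V)\in R_G^d(X^V)$. It depends only on the virtual bundle and its string structure, it is natural in $X$, $G$ and $R$, and
\[
\gamma(0)=1,\qquad\gamma(V\oplus V')=\gamma(V)\gamma(V').
\]
Multiplication by $\gamma(V)$ is an equivalence $F(X_+,R_G)\simeq F(X^V,\Sigma^dR_G)$.
\end{Theorem}

\begin{proof}
By \eqref{e-borel}, a string structure is a lift of $V-d$ to a map $X\mmod G\to\Omega^\infty M$. Theorem \ref{t-main} then gives a compatible family of equivalences $J(V_x)\simeq\Sigma^dR_A$. By \eqref{e-fibers}, this family is a class $\gamma(V)$.

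The construction uses only the map to $\Omega^\infty M$, which gives stability and naturality. The two formulas hold because the null-homotopy is one of maps of spectra. They imply that $\gamma(V)\gamma(-V)=1$ for the inverse string structure on $-V$, which gives the last statement.
\end{proof}

For a map $t\colon X_G\to\Omega^\infty\tau_{\le4}ko$, use \eqref{e-borel} to define twisted cohomology by
\[
R_G^*(X;t)=\pi_{-*}\lim_x\map_{R_A}(\theta(t_x),R_A).
\]
This applies in particular to maps $X_G\to K(\Z,4)$. The homotopy $\theta b\simeq J$ and \eqref{e-fibers} give the following.

\begin{Corollary}\label{t-twist}
For every virtual $G$-vector bundle $V$ there is a natural, multiplicative isomorphism $R_G^*(X^V)\cong R_G^*(X;b(V))$. If $V$ has rank $d$, then a spin structure on $V_G$ determines an isomorphism
\[
R_G^{*+d}(X^V)\cong R_G^*(X;\lambda(V_G)).
\]
\end{Corollary}

\section{Comparison with earlier orientations}\label{s-comp}

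\subsection{The nonequivariant case}
At the trivial group, Theorem \ref{t-main} gives a null-homotopy of $\tau_{\ge8}ko\to\pic(R)$. By \cite{ABGHR} this is an $E_\infty$ map $\sigma\colon M\mathrm{String}\to R$.

\begin{Proposition}\label{t-ahs}
The image of $\gamma(V)$ in Borel cohomology is the Thom class which $\sigma$ assigns to $V_G$. For every chart $R$, the restriction of $\sigma$ to $MU\langle6\rangle$ is the sigma orientation of \cite{AHS}. In particular, the genus of $\sigma\colon M\mathrm{String}\to\TMF$ is the Witten genus.
\end{Proposition}

\begin{proof}
The first statement is naturality for $EG\times X\to X$, since $(EG\times X)\mmod G$ is the constant presheaf $X_G$.

For the second, let $V=(1-L_1)(1-L_2)(1-L_3)$, a virtual representation of $\T^3$. By \cite{AHS}, a ring map $MU\langle6\rangle\to R$ is determined by the Thom class it gives to $V$ over $(B\T)^3$. The sigma orientation is the one for which this class is the completion of the cubical structure on the ideal sheaf $\mathcal I(0)$ of the origin.

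By (E2), $\gamma(V)$ trivializes $\pi_0\Ell_{\T^3}(S^V)=\Theta^3\mathcal I(0)$ over all of $E^3$, and it takes the canonical value at the origin. Units on the underlying scheme of $E^3$ come from the base. So there is only one such trivialization, namely the cubical structure.

The last statement follows because $\pi_*MU\langle6\rangle\to\pi_*M\mathrm{String}$ is rationally onto.
\end{proof}

\subsection{Grojnowski's theory}
Let $C=\C/\Lambda$, and let $HP$ be periodic ordinary cohomology with complex coefficients. The rationalization of a chart is formal, since its homotopy ring is smooth. So a complex point classifying $C$ makes $HP$ an algebra over a chart. We scale the periodicity class so that the orientation is given by the coordinate of $\C$.

For a finite $\T$-CW complex $X$, let $\cF(X)$ be the analytification of the $\Z/2$-graded homotopy sheaf of $\Ell_\T(X_+)$ over $HP$. We recall why this is Grojnowski's sheaf. By (E2), $\cF(X)$ is coherent, and
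\begin{equation}\label{e-loc}
\cF(X)\longrightarrow\cF(X^\T)=H^*(X^\T)\otimes\cO_C
\end{equation}
is an isomorphism away from finitely many torsion points. The completion at the origin is computed by the spaces $X\times S(nL)$, where $L$ is the standard character, so it is $HP^*(X_\T)$.

If $a$ has order $n$, put $X^a=X^{\T[n]}$. The cells outside $X^a$ contribute sheaves supported away from $a$. The sheaf $\cF(X^a)$ is pulled back along $[n]$, so it is invariant under translation by $a$. Thus the completion of \eqref{e-loc} at $a$ is the translate of the restriction $HP^*(X^a_\T)\to HP^*(X^\T_\T)$.

Grojnowski's sheaf has the same description, by its definition \cite[\S6]{And}. By formal gluing, the target of \eqref{e-loc} and these completed maps determine the source functorially. So the two sheaves agree, naturally and multiplicatively. The same argument applies to pairs.

\begin{Corollary}
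Let $V=V_0-V_1$ be a difference of $\T$-equivariant spin bundles over a finite $\T$-CW complex, with $\lambda(V_\T)=0$. Then Grojnowski's Thom sheaf of $V$ has a canonical trivialization. It is stable, natural and exponential, and its completion at the origin is the sigma orientation of $V_\T$.
\end{Corollary}

\begin{proof}
Choose a string structure refining the spin structure. Multiplication by $\gamma(V)$ identifies $\cF(X^{V_1})$ with $\cF(X^{V_0})$, up to the shift by the rank, with inverse given by $\gamma(-V)$. By Theorem \ref{t-thom} and Proposition \ref{t-ahs}, it remains to show that the choice does not matter.

Two choices differ by a $\T$-map from $X$ to $K=\Map(E\T,K(\Z,3))$. Their Thom classes differ by the pullback of a universal unit on $K$, whose value at the base point is $1$. If $a$ has order $n$, then $K^a\simeq K(\Z,3)\times B\Z/n$ is rationally a $3$-sphere with a $\T$-fixed base point. So $HP^0(K^a_\T)=HP^0(B\T)$, and the completion of the unit at $a$ is $1$. By \eqref{e-loc}, a global section of $\cF(X)$ is determined by its completions at the torsion points.
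\end{proof}

This recovers the main theorem of \cite{And}, without a choice of orientations on the fixed sub-bundles. It also accounts for Ando's observation that his class does not depend on a string structure.

\end{document}
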